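\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Fill}{\operatorname{Fill}}

\begin{document}

\title[Integral fillings and Hodge systems]{Integral fillings and endpoint
$L^1$ estimates for Hodge systems with integer fluxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the least area of an integral current with a given
boundary in $\R^d$ is at most a dimensional constant times the least mass of a
real current with that boundary. As a consequence, every integrable $k$-form $F$
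with integer fluxes, $1\le k\le d-1$, can be written as $F=\dd Z+R$, where $R$
is an integer rectifiable current and
$$
\|Z\|_{\dot B^{0,1}_{d/(d-1),1}(\R^d)}+\M(R)\le C\|F\|_{L^1(\R^d)}.
$$
The proof rests on a new trilinear endpoint estimate for divergence free fields,
which reduces the problem to R. Young's theorem on cycles modulo two.
\end{abstract}

\maketitle

\section{Introduction}

A closed differential form with integrable coefficients has a better primitive
than general elliptic theory predicts. This discovery of J. Bourgain and
H. Brezis \cite{BB} was developed by L. Lanzani and E. Stein \cite{LS} and by
J. Van Schaftingen \cite{VS}, and was carried to the endpoint of the Lorentz and
Besov-Lorentz scales in \cite{HS,Stolyarov,HRS} (see \cite{Arsenio,GHS} for recent
developments). We start from the form given to it by F. Hernandez, B. Rai\c{t}\u{a}
and D. Spector \cite[Theorems 1.1 and 1.3]{HRS}: if $1\le k\le d-1$ and
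$G\in L^1(\R^d;\Lambda^k\R^d)$ is closed, then $Z=\dd^*(-\Delta)^{-1}G$ satisfies
\begin{align}\label{HRS}
\dd Z=G,\qquad \dd^*Z=0,\qquad
\|Z\|_{\dot B^{0,1}_{d/(d-1),1}(\R^d)}\le C\|G\|_{L^1(\R^d)}.
\end{align}
The norm on the left is the sum of the $L^{d/(d-1),1}$ norms of the
Littlewood--Paley pieces of $Z$.

Such inequalities came out of the study of maps into the circle \cite{BBM}, where
the forms one meets are closed only modulo the integers. The same is true of
pullbacks of the normalized volume form by Sobolev maps into a sphere \cite{ABO},
and of curvatures of line bundles with monopoles \cite{PR}. Before \eqref{HRS} can
be used, the singularities must be cut away along a surface with \emph{integer}
multiplicity, and one needs to bound the area of this surface by the $L^1$ norm of
the form. Our aim is to show that this can always be done.

The obstacle is an old question on the Plateau problem. Write $\M$ for the mass,
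and for an $(m-1)$-current $T$ in $\R^d$ let
\begin{align*}
\Fill_\R(T)&:=\inf\{\M(U):U\text{ is an $m$-current},\ \partial U=T\},\\
\Fill_\Z(T)&:=\inf\{\M(R):R\text{ is an integral $m$-current},\ \partial R=T\}.
\end{align*}
As in \cite{Federer}, integral currents have compact support. A $k$-form is a
real filling, of dimension $m=d-k$, of its own singularities, so the inequality
we need is
\begin{align}\label{gap}
\Fill_\Z(T)\le C\Fill_\R(T).
\end{align}
For integral $T$ the two quantities agree if $m=1$ or $m=d-1$ \cite{Federer74};
see also \cite{BM}. These are the divergence free and curl free cases, in which one
has Smirnov's decomposition \cite{Smirnov} and the coarea formula. In between they
differ. L.\,C. Young \cite{LCYoung} found a curve $T$ in $\R^4$ with
$\Fill_\Z(2T)<2\Fill_\Z(T)$, and F. Morgan \cite{Morgan} and B. White \cite{White}
found examples for the other multiples. The question of how large the saving can
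be goes back to these examples; see \cite{Brothers,Young}. The strongest result we
know of is due to R. Young \cite{Young}, who proved
$\Fill_\Z(T)\le C(d,p)\Fill_\Z(pT)$ for each fixed $p\in\mathbb N$. Since
$\Fill_\R(T)=\lim_p\Fill_\Z(pT)/p$, the inequality \eqref{gap} asks that $C(d,p)$
decay like $1/p$. This was left open in \cite{Young}, and to our knowledge has
remained so, even for curves in $\R^4$.

Let us describe how we prove \eqref{gap}. After discretization, a real filling of
an integral cycle is a $k$-cochain on $\Z^d$ which is closed as a cochain with
values in $\T=\R/\Z$. The task is to lift it to a closed real cochain of
comparable $\ell^1$ norm. We lift its fluxes separately on each dyadic grid and
then repair the discrepancies. A multiscale comparison of this kind is used in
\cite{Young}, where it is credited to L. Guth, and by itself it loses a logarithm,
as each scale may cost as much as the whole mass. However, if the lifting rule is
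an \emph{odd} function, then a flux which enters a cube through one facet and
leaves through another produces no discrepancy. An error requires three facets.

This leads to the following endpoint estimate. For a divergence free
$F\in C_c^\infty(\R^d;\R^d)$, let $\tau_F(x,r)$ be the product of the three largest
of the numbers $\min\{|\int_fF\cdot n|,1\}$, where $f$ runs over the facets of
$x+[0,r]^d$. We will show that
\begin{align}\label{threeflux}
\int_0^\infty\int_{\R^d}\tau_F(x,r)\,dx\,\frac{dr}{r^d}\le C\|F\|_{L^1(\R^d;\R^d)}.
\end{align}
With two factors in place of three this fails logarithmically for a single loop.
As in \cite{HS,HRS}, we prove it by decomposing the field into loops, and we deduce
the case of general degree from the divergence free case.

There is no odd lifting rule on all of $\T$, because $\frac12=-\frac12$ there. We
therefore lift to $\R\times\Z/2\Z$ instead, cutting the circle at a random place as
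one does when lifting $BV$ maps \cite{DI}. What remains is a cycle modulo two, to
which the theorem of \cite{Young} applies. In this way we obtain

\begin{theorem}\label{filling}
Let $1\le m\le d-1$. There exists $C=C(d)>0$ such that
\begin{align*}
\Fill_\R(T)\le\Fill_\Z(T)\le C\Fill_\R(T)
\end{align*}
for all integral $(m-1)$-currents $T$ in $\R^d$.
\end{theorem}

We now return to Hodge systems. We say that $F\in L^1(\R^d;\Lambda^k\R^d)$ has
\emph{integer fluxes} if
\begin{align*}
\int_{\partial(x+r[0,1]^J)}F\in\Z
\end{align*}
for every set $J$ of $k+1$ coordinate directions and almost every
$(x,r)\in\R^d\times(0,\infty)$. We identify a $k$-form $F$ with the
$(d-k)$-current $\varphi\mapsto\int F\wedge\varphi$.

\begin{theorem}\label{hodge}
Let $1\le k\le d-1$. There exists $C=C(d)>0$ with the following property. If
$F\in L^1(\R^d;\Lambda^k\R^d)$ has integer fluxes, then there are an integer
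multiplicity rectifiable $(d-k)$-current $R$ and a $(k-1)$-form $Z$ such that
\begin{align*}
\dd Z&=F-R,\\
\dd^*Z&=0,
\end{align*}
and
\begin{align*}
\|Z\|_{\dot B^{0,1}_{d/(d-1),1}(\R^d;\Lambda^{k-1}\R^d)}+\M(R)
\le C\|F\|_{L^1(\R^d;\Lambda^k\R^d)}.
\end{align*}
\end{theorem}

The new assertion here is the existence of $R$, after which the bound for $Z$ is
\eqref{HRS}. Results of this kind were known for $k=1$ and $k=d-1$ (see
\cite{DI,BM,CG}) and for pullbacks by maps into spheres \cite{ABO}, where $R$ is a
level set of the map. The hypothesis on the fluxes is also necessary.

Theorem \ref{filling} has several further consequences. Denote by
$\mathcal F_\R(T)$ and $\mathcal F_\Z(T)$ the infimum of $\M(X)+\M(Y)$ over the
decompositions $T=X+\partial Y$ into compactly supported real currents and into
integral currents, respectively.

\begin{corollary}\label{duality}
There exists $C=C(d)>0$ such that the following hold for $1\le m\le d-1$.
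\begin{enumerate}
\item For every integral $(m-1)$-current $T$ and every $p\in\mathbb N$,
\begin{align*}
\Fill_\Z(T)&\le\frac Cp\Fill_\Z(pT),\\
\Fill_\Z(T)&\le C\sup\{T(\varphi):\varphi\in C_c^\infty(\R^d;\Lambda^{m-1}\R^d),\
\|\dd\varphi\|_{L^\infty}\le1\}.
\end{align*}
\item For every integral current $T$ in $\R^d$, one has
$\mathcal F_\Z(T)\le C\mathcal F_\R(T)$.
\item For every $p\ge2$, every cellular $m$-cycle modulo $p$ in the unit grid is
congruent to an integral cellular cycle of at most $C$ times its mass.
\end{enumerate}
\end{corollary}

In (3) the mass is computed from the representatives in $(-p/2,p/2]$, and the point
is that $C$ does not depend on $p$. The second inequality in (1) says that every
area minimizing integral current is calibrated up to a dimensional constant.

The paper is arranged as follows. In Section \ref{sec:flux} we prove
\eqref{threeflux} and its discrete version. In Section \ref{sec:lifting} we use the
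latter to lift cocycles from $\T$ to $\R$. In Section \ref{sec:hodge} we deduce
Theorems \ref{filling} and \ref{hodge} and Corollary \ref{duality}. In Section
\ref{sec:optimal} we discuss the sharpness of the hypotheses, and a case in which
the theorem of \cite{Young} is not needed. Throughout, $C$ denotes a constant which
depends only on $d$.

\section{Flux Estimates for Divergence Free Fields}\label{sec:flux}

Let $1\le n\le d$. By a box in $\R^n$ we mean a product of closed intervals with
integer endpoints. For an integer $q\ge0$, let $\Q_q=\Q_q(\R^n)$ be the family of
all boxes each of whose sides has length $2^q$ or $2^{q+1}$. A \emph{lattice plane}
is an integer translate of a coordinate subspace, and we use the same notation
inside such a plane.

We first show that a finite measure cannot be spread out at many scales. The
function $\Psi(t):=1-e^{-t}$ is increasing, concave and subadditive on
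$[0,\infty)$, and
\begin{align}\label{Psi}
\Psi(t)\le\min\{t,1\}\le2\Psi(t),\qquad
\Psi(a)+\Psi(b)-\Psi(a+b)=\Psi(a)\Psi(b).
\end{align}
Fix a power of two $M>8d$. The \emph{tiles} of a box $Q=x+\prod_a[0,\ell_a]$ are
the $(2M)^n$ disjoint sets $x+\prod_a[z_a\ell_a,(z_a+1)\ell_a)$ with $z_a\in\Z$,
$-M\le z_a<M$, and $\widehat Q$ denotes their union. For a finite positive measure
$\nu$ put
\begin{align*}
S(\nu,Q):=\sum_{Q'\text{ tile of }Q}\Psi(\nu(Q'))-\Psi(\nu(\widehat Q))\ge0.
\end{align*}
If $W,W'\subset\widehat Q$ are Borel sets and no tile meets both, then
\begin{align}\label{separated}
\Psi(\nu(W))\Psi(\nu(W'))\le S(\nu,Q).
\end{align}
To see this, divide the tiles into those which meet $W$ and the others, apply
subadditivity to each group, and use the identity in \eqref{Psi}.

\begin{lemma}\label{spread}
For every finite positive measure $\nu$ on $\R^n$,
\begin{align*}
\sum_{q\ge0}2^{-qn}\sum_{Q\in\Q_q}S(\nu,Q)\le C\nu(\R^n).
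\end{align*}
\end{lemma}

\begin{proof}
Fix one of the $2^n$ shapes $\beta\in\{1,2\}^n$, let
$Q_q=\prod_a[0,2^q\beta_a)$, and set
\begin{align*}
g_q:=\frac1{|Q_q|}\sum_{x\in\Z^n}\Psi(\nu(x+Q_q)).
\end{align*}
Each point lies in exactly $|Q_q|$ of the translates, so $0\le g_q\le\nu(\R^n)$.
If $2M=2^j$, then
\begin{align*}
\frac1{|Q_q|}\sum_{x\in\Z^n}S(\nu,x+\overline{Q_q})=(2M)^n(g_q-g_{q+j}).
\end{align*}
The sum over $q$ telescopes and is at most $j(2M)^n\nu(\R^n)$.
\end{proof}

Now let $n\ge2$. A \emph{flow} on $\Z^n$ is a finitely supported real function $V$
on the unit $(n-1)$-faces of the lattice, each face carrying its standard normal.
We regard it as a flow along the edges of the dual lattice $(\Z+\frac12)^n$, and we
write $\|V\|$ for its $\ell^1$ norm. For a facet $f$ of a box, $V(f)$ is the total
flux through $f$. The flow is divergence free if the net flux out of each unit cube
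is zero. Finally, we set
\begin{align*}
\tau(V,Q):=\max\prod_{j=1}^3\min\{|V(f_j)|,1\},
\end{align*}
the maximum being taken over triples of distinct facets of $Q$.

\begin{proposition}\label{three}
If $V$ is a divergence free flow on $\Z^n$, then
\begin{align*}
\sum_{q\ge0}2^{q(1-n)}\sum_{Q\in\Q_q}\tau(V,Q)\le C\|V\|.
\end{align*}
\end{proposition}

The idea is that if three strands leave a box and go far away, then many
hyperplanes meet two of them at separated points, and Lemma \ref{spread} limits how
often this can happen. Counting the scales at which a projection fails to be
injective is a familiar device in quantitative rectifiability, cf.~\cite{Jones}.

\begin{proof}
By the decomposition of a circulation into cycles (see \cite{Schrijver}), there are
finitely many simple oriented loops $\gamma$ in the dual lattice, and weights
$w_\gamma>0$, such that
\begin{align*}
V=\sum_\gamma w_\gamma\gamma,\qquad\sum_\gamma w_\gamma|\gamma|=\|V\|.
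\end{align*}
For a hyperplane $H$ let
$\nu_H:=\sum_\gamma w_\gamma\mathcal H^0|_{\gamma\cap H}$, and write $\nu_{e,t}$ in
the case $H=\{x\cdot e=t\}$, $|e|=1$. Loops cross lattice hyperplanes transversally
and only at centers of unit faces. Hence
\begin{align}\label{crofton}
\sum_{H\text{ lattice hyperplane}}\nu_H(H)=\|V\|,\qquad
\int_\R\nu_{e,t}(\R^n)\,dt\le\|V\|.
\end{align}

Fix $Q\in\Q_q$ with center $c$, and let $B$ be the open ball with center $c$ and
radius $8n2^q$. Then $Q\subset B(c,n2^q)$ and $\overline B\subset\widehat Q$. Let
$f_1,f_2,f_3$ be facets which realize $\tau(V,Q)$. Let $H_j$ be the hyperplane
containing $f_j$, and $H_j^+$ the open half space bounded by $H_j$ and disjoint
from $Q$.

An \emph{excursion} into $H_j^+$ is a subarc of a loop $\gamma$ which has its
endpoints on $H_j$ and otherwise lies in $H_j^+$. We give it the weight $w_\gamma$.
Its endpoints are crossings of opposite signs, so only the excursions with exactly
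one endpoint in $f_j$ contribute to $V(f_j)$. Let $\varepsilon_j$ be the total
weight of those among them which are contained in $B$. We follow each of the
remaining ones from its endpoint in $f_j$ until it first meets $\partial B$, and
call this subarc a \emph{ray} from $f_j$. Distinct rays from $f_j$ which belong to
the same loop are disjoint. Therefore, for any hyperplane $H$ and $W\subset H$, the
rays from $f_j$ which meet $W$ have total weight at most $\nu_H(W)$.

For $i\ne j$ let $\lambda_{ji}$ be the total weight of the rays from $f_j$ which
meet $H_i$, and let $\lambda_j$ be the total weight of those which meet neither of
these two hyperplanes. With $a_j:=\Psi(|V(f_j)|)$, subadditivity gives
\begin{align*}
a_j\le\varepsilon_j+\sum_{i\ne j}\Psi(\lambda_{ji})+\Psi(\lambda_j).
\end{align*}
If $b_j:=\min\{a_j,\Psi(\lambda_j)\}$, then
$a_1a_2a_3-b_1b_2b_3\le\sum_j(a_j-b_j)\prod_{i\ne j}a_i$. As $a_i\le1$, we find
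\begin{align*}
\frac18\tau(V,Q)\le a_1a_2a_3
&\le\sum_j\varepsilon_j+\sum_{i\ne j}a_i\Psi(\lambda_{ji})
+\prod_j\Psi(\lambda_j)\\
&=:I(Q)+II(Q)+III(Q).
\end{align*}

For $I$, fix an excursion to one side of a lattice hyperplane $H$, and let
$\rho\ge1$ be the distance between its endpoints. It can contribute to $I(Q)$,
$Q\in\Q_q$, only if $\rho\le16n2^q$ and $Q$ has a facet in $H$ which contains exactly
one of the endpoints. There are at most $C\rho2^{q(n-2)}$ such boxes, and
\begin{align*}
\sum_{q:\,16n2^q\ge\rho}2^{q(1-n)}\rho\,2^{q(n-2)}\le C.
\end{align*}
The excursions from all lattice hyperplanes have total weight $\|V\|$, so
\begin{align}\label{first}
\sum_q2^{q(1-n)}\sum_{Q\in\Q_q}I(Q)\le C\|V\|.
\end{align}

For $II$, a ray from $f_j$ can meet $H_i$ only at points of
$H_j^+\cap\overline B$. Such points lie in $\widehat{f_i}\setminus f_i$, where
$f_i$ is viewed as a box in $H_i\simeq\R^{n-1}$. Thus
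$\lambda_{ji}\le\nu_{H_i}(\widehat{f_i}\setminus f_i)$, while
$|V(f_i)|\le\nu_{H_i}(f_i)$ and $\nu_{H_i}$ does not charge the relative boundary
of $f_i$. By \eqref{separated},
\begin{align*}
a_i\Psi(\lambda_{ji})\le S(\nu_{H_i},f_i).
\end{align*}
Each $f\in\Q_q(H)$ is a facet of at most four boxes in $\Q_q$. Lemma \ref{spread} in
dimension $n-1$ and \eqref{crofton} now give
\begin{align}\label{second}
\sum_q2^{q(1-n)}\sum_{Q\in\Q_q}II(Q)\le C\sum_H\nu_H(H)=C\|V\|.
\end{align}

For $III$, observe that, apart from their initial points, the rays counted in
$\lambda_j$ lie in
\begin{align*}
W_j:=\big(\widehat Q\cap H_j^+\big)\setminus\bigcup_{i\ne j}\overline{H_i^+},
\end{align*}
and that no tile of $Q$ meets two of the sets $W_j$. Each ray ends at a point
$c+8n2^qv$ with $|v|=1$. Let $\mathcal E$ be a fixed finite $\frac18$-net of the
unit sphere. For each $j$ choose $e_j\in\mathcal E$ such that the rays counted in
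$\lambda_j$ with $|v-e_j|\le\frac18$ have total weight at least
$\lambda_j/\#\mathcal E$, and keep only these rays. As $|e_1+e_2+e_3|^2\ge0$, we may
assume after relabeling that $e_1\cdot e_2\ge-\frac12$. Then
$u=(e_1+e_2)/|e_1+e_2|$ satisfies $u\cdot e_1=u\cdot e_2\ge\frac12$. Choose
$e\in\mathcal E$ with $|e-u|\le\frac18$. All the rays we have kept from $f_1$ and
$f_2$ have $v\cdot e\ge\frac14$, and so they meet each hyperplane $\{x\cdot e=t\}$
with $n2^q<t-c\cdot e<2n2^q$. For these $t$,
\begin{align*}
\nu_{e,t}(W_j)\ge\lambda_j/\#\mathcal E,\qquad j=1,2.
\end{align*}
The concavity of $\Psi$ and \eqref{separated} yield
\begin{align*}
III(Q)\le C2^{-q}\sum_{e\in\mathcal E}\int_\R S(\nu_{e,t},Q)\,dt.
\end{align*}
By Lemma \ref{spread} in dimension $n$ and \eqref{crofton},
\begin{align}\label{third}
\sum_q2^{q(1-n)}\sum_{Q\in\Q_q}III(Q)
\le C\sum_{e\in\mathcal E}\int_\R\nu_{e,t}(\R^n)\,dt\le C\|V\|.
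\end{align}
The proposition is the sum of \eqref{first}, \eqref{second} and \eqref{third}.
\end{proof}

To obtain \eqref{threeflux}, apply the proposition with $n=d$ to the fluxes of $F$
through the faces of $\epsilon(y+\Z^d)$, and average over $y\in[0,1]^d$. This gives
\begin{align*}
\sum_{q\ge0}(2^q\epsilon)^{1-d}\int_{\R^d}\tau_F(x,2^q\epsilon)\,dx\le C\|F\|_{L^1}.
\end{align*}
Integrate over $(\epsilon_0,2\epsilon_0)$ with respect to $d\epsilon/\epsilon$, and
let $\epsilon_0\to0$.

\section{Lifting Estimates on the Lattice}\label{sec:lifting}

By a \emph{grid} we mean a set $\Lambda=y+\prod_{a=1}^d\ell_a\Z$ with $y\in\Z^d$ and
$\ell_a\in\mathbb N$. Its $j$-cells are the boxes
$\sigma=x+\prod_{a\in I}[0,\ell_a]$, where $x\in\Lambda$ and $I$ is a set of $j$
directions, with their standard orientations. A $j$-cochain with values in a normed
abelian group is a \emph{finitely supported} function $\omega$ on the $j$-cells,
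extended additively to chains. We set
\begin{align*}
\delta\omega(\sigma):=\omega(\partial\sigma),\qquad
w(\sigma):=\prod_{a\notin I}\ell_a,\qquad
\|\omega\|:=\sum_\sigma w(\sigma)|\omega(\sigma)|,
\end{align*}
and call $\omega$ a cocycle if $\delta\omega=0$. On $\Z^d$ the norm is the $\ell^1$
norm. Replacing each cell by its dual cell identifies $k$-cochains on $\Z^d$ with
cellular $(d-k)$-chains of the dual grid. Under this identification $\delta$ becomes
$\pm\partial$ and the norm becomes the mass. On $\T=\R/\Z$ we use the distance to
zero as the norm. The goal of this section is

\begin{theorem}\label{lifting}
Let $1\le k\le d-1$. For every $\T$-valued $k$-cocycle $A$ on $\Z^d$ there is a real
$k$-cocycle $\widetilde A$ with $\widetilde A\equiv A\pmod1$ and
$\|\widetilde A\|\le C\|A\|$.
\end{theorem}

We will use the case of modulus two of the main theorem of \cite{Young}.

\begin{theorem}[R. Young]\label{young}
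For every cellular cycle $Y$ modulo two in the unit grid of $\R^d$, there is an
integral cellular cycle $\widetilde Y\equiv Y\pmod2$ with
$\M(\widetilde Y)\le C(d)\M(Y)$.
\end{theorem}

Let $\Gamma:=\R\times\Z/2\Z$, with the norm $|(t,\epsilon)|=|t|+\epsilon$ for
$\epsilon\in\{0,1\}$, and let $\pi:\Gamma\to\T$ be the homomorphism
$\pi(t,\epsilon)=t+\epsilon/2$. Choose $\xi$ uniformly at random in
$[\frac1{16d},\frac1{8d}]$, and define $\Phi=\Phi_\xi:\T\to\Gamma$ by
\begin{align*}
\Phi(t+\Z):=\begin{cases}(t,0)&\text{if }|t|\le\xi,\\
(t-\frac12,1)&\text{if }\xi<t<1-\xi.\end{cases}
\end{align*}
Then $\pi(\Phi(a))=a$, $\Phi(-a)=-\Phi(a)$ and $|\Phi(a)|\le C|a|$.

\begin{lemma}\label{rounding}
Let $3\le r\le2d$, and let $a_1,\dots,a_r\in\T$ satisfy $\sum_ja_j=0$ and
$|a_1|\ge\dots\ge|a_r|$. Then
\begin{align*}
\E_\xi\Big|\sum_{j=1}^r\Phi(a_j)\Big|\le C|a_1||a_2||a_3|.
\end{align*}
\end{lemma}

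\begin{proof}
The sum has norm at most $3d$, so we need only bound the probability that it is not
zero. If $|a_1|\le\xi$, then the sum is $(t,0)$, where $t$ is an integer with
$|t|\le2d\xi<1$, so it vanishes. We may thus assume $|a_1|>\frac1{16d}$. Then
$|a_2|\ge|a_1|/(2d)$, and it is enough to bound the probability by $C\eta$, where
$\eta:=\sum_{j\ge3}|a_j|\le2d|a_3|$.

For this we may assume $\eta\le\frac1{16d}$. Then $\sum_{j\ge3}\Phi(a_j)=(b,0)$ with
$|b|\le\eta$. Suppose that $|a_1|>\xi+\eta$. Then $a_1$ has a representative
$t\in(\xi+\eta,1-\xi-\eta)$, and $t+b\in(\xi,1-\xi)$ represents $-a_2$. Hence
$-\Phi(a_2)=\Phi(a_1)+(b,0)$, and the sum again vanishes. It can therefore be nonzero
only if $|a_1|-\eta\le\xi<|a_1|$, an event of probability at most $16d\eta$.
\end{proof}

We also need the maps which compare two grids. Suppose that $\Lambda'$ is obtained
from $\Lambda$ by doubling one side length $\ell_i$. Let $\operatorname{sd}$ be the
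chain map which subdivides a cell of $\Lambda'$ into one or two cells of $\Lambda$.
Let $\kappa$ be the chain map from $\Lambda$ to $\Lambda'$ which, in the $i$-th
variable, collapses the left half $I_-$ of each interval $I$ of $\Lambda'$ to its left
endpoint and stretches the right half $I_+$ onto $I$. In one variable, let $K$ send
the midpoint of $I$ to $I_-$, and all other cells to zero. Then
\begin{align*}
\mathrm{id}-\operatorname{sd}\kappa=\partial K+K\partial.
\end{align*}
Indeed, both sides vanish on the endpoints of $I$, and they send the midpoint, $I_-$
and $I_+$ to $\partial I_-$, $I_-$ and $-I_-$, respectively. The identity persists
after tensoring with the identity in the other variables, the $i$-th being written
first. For cochains put $P\omega:=\omega\circ\operatorname{sd}$,
$\iota\omega:=\omega\circ\kappa$ and $h\omega:=\omega\circ K$. The maps $P$ and
$\iota$ commute with $\delta$, and
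\begin{align}\label{homotopy}
\mathrm{id}-\iota P=\delta h+h\delta,\qquad
\|\iota\omega\|=\|\omega\|,\qquad\|h\omega\|\le\ell_i\|\omega\|.
\end{align}
For the second relation, note that a cell of $\Lambda'$ is the image under $\kappa$
either of one cell of the same weight or of two cells of half the weight. For the
third, note that $K$ is injective on the cells it does not annihilate, and that
$w(\sigma)=\ell_iw(K\sigma)$ for these.

\begin{proof}[Proof of Theorem \ref{lifting}]
Let $N$ be large, and let $y$ be uniform in $\{0,\dots,2^N-1\}^d$ and independent of
$\xi$. For $0\le s\le Nd$ write $s=qd+r$ with $q=q(s)$ and $0\le r<d$. Let $\Lambda_s$
be the grid through $y$ with side lengths $2^{q+1}$ in the first $r$ directions and
$2^q$ in the others. Thus $\Lambda_0=\Z^d$, and $\Lambda_s$ arises from
$\Lambda_{s-1}$ by doubling a side of length $2^{q(s-1)}$. Denote by
$P_s,\iota_s,h_s$ the associated maps. Let $A_s:=P_s\cdots P_1A$, which is a cocycle
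on $\Lambda_s$, and define the $\Gamma$-valued cochains
\begin{align*}
B_s:=\Phi\circ A_s,\qquad D_s:=B_s-P_sB_{s-1},\qquad E_s:=\delta B_s.
\end{align*}
Both $D_s$ and $E_s$ take values in $\ker\pi$. We claim that
\begin{align}\label{errors}
\E\sum_{s=1}^{Nd}\Big(\|D_s\|+2^{q(s-1)}\|E_{s-1}\|\Big)\le C\|A\|,
\end{align}
with $C$ independent of $N$.

An integer translate $\sigma$ of a $j$-cell of $\Lambda_s-y$ is a cell of $\Lambda_s$
with probability $1/(w(\sigma)|\sigma|)$, where $|\sigma|$ is its $j$-dimensional
volume. Hence, for any nonnegative function $g$ of boxes,
\begin{align}\label{average}
\E_y\sum_{\sigma\text{ $j$-cell of }\Lambda_s}w(\sigma)g(\sigma)
\le2^{-q(s)j}\sum_{L}\sum_{\sigma\in\Q_{q(s)}(L)}g(\sigma),
\end{align}
where $L$ runs over the lattice $j$-planes.

We first treat $D_s$. It vanishes on a $k$-cell $\sigma$ of $\Lambda_s$ unless
$\sigma$ is the union of two cells $\sigma',\sigma''$ of $\Lambda_{s-1}$, and in that
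case the three cells have the same weight. Let $L$ be the lattice $k$-plane which
contains them. Let $\nu_L$ be the measure which places at the center of each unit
$k$-cell of $L$ the norm of the value of $A$ on that cell. Since $\Phi$ is odd, Lemma
\ref{rounding}, \eqref{Psi} and \eqref{separated} give
\begin{align*}
\E_\xi|D_s(\sigma)|\le C|A(\sigma')||A(\sigma'')|
\le C\Psi(\nu_L(\sigma'))\Psi(\nu_L(\sigma''))\le CS(\nu_L,\sigma').
\end{align*}
Each value of $q(s)$ is taken at most $d$ times. By \eqref{average} for
$\Lambda_{s-1}$ and Lemma \ref{spread} in dimension $k$,
\begin{align*}
\E\sum_s\|D_s\|\le C\sum_L\nu_L(L)=C\|A\|.
\end{align*}

We next treat $E_s$. Let $L$ be a lattice plane of dimension $n=k+1$. The
representatives in $(-\frac12,\frac12]$ of the values of $A$ on the unit $k$-cells of
$L$ form a flow $U$ on $L\simeq\Z^n$ with integer divergence and $\|U\|=\|A|_L\|$.
By the integrality of minimum cost flows (see \cite{Schrijver}), there is an integer
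flow $U'$ with the same divergence and $\|U'\|\le\|U\|$. Then $V_L:=U-U'$ is
divergence free, it is congruent to $A|_L$, and $\|V_L\|\le2\|A|_L\|$. In particular
$|A(f)|\le\min\{|V_L(f)|,1\}$ for each facet $f$ of a box in $L$. If $Q\subset L$ is
an $n$-cell of $\Lambda_s$, we apply Lemma \ref{rounding} to the signed values of $A$
on its $2n$ facets. Using again that $\Phi$ is odd, we obtain
\begin{align*}
\E_\xi|E_s(Q)|\le C\tau(V_L,Q).
\end{align*}
By \eqref{average} and Proposition \ref{three},
\begin{align*}
\E\sum_s2^{q(s)}\|E_s\|
\le C\sum_L\sum_q2^{q(1-n)}\sum_{Q\in\Q_q(L)}\tau(V_L,Q)\le C\sum_L\|A|_L\|.
\end{align*}
Each unit $k$-cell lies in $d-k$ of the planes $L$, so \eqref{errors} is proved.

Since $k<d$, every $k$-cell of $\Lambda_{Nd}$ lies in a hyperplane
$\{x_a=t\}$ with $t\in y_a+2^N\Z$. For large $N$, with probability at least
$\frac34$ none of these hyperplanes meets the support of $A$, and then $A_{Nd}=0$ and
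$E_{Nd}=0$. By Markov's inequality we may fix $y$ and $\xi$ for which this holds and
the sum in \eqref{errors} is at most $C\|A\|$.

As $\delta E_{s-1}=0$ and $P_sE_{s-1}=E_s-\delta D_s$, the first identity in
\eqref{homotopy} gives
\begin{align*}
E_{s-1}-\iota_sE_s=\delta(h_sE_{s-1}-\iota_sD_s).
\end{align*}
Apply $\iota_1\cdots\iota_{s-1}$ and sum over $s$. The left side telescopes to
$E_0=\delta B_0$, and therefore
\begin{align*}
B:=B_0-\sum_{s=1}^{Nd}\iota_1\cdots\iota_{s-1}(h_sE_{s-1}-\iota_sD_s)
\end{align*}
is a $\Gamma$-valued cocycle on $\Z^d$. The terms of the sum take values in
$\ker\pi$, so $\pi\circ B=A$. By \eqref{homotopy} and the choice of $y$ and $\xi$, we
have $\|B\|\le C\|A\|$.

Finally, write $B=(X,Y)$, where $X$ is a real cocycle and $Y$ is a cocycle modulo
two. Theorem \ref{young} in the dual grid gives an integer cocycle
$\widetilde Y\equiv Y\pmod2$ with $\|\widetilde Y\|\le C\|Y\|$. Then
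$\widetilde A:=X+\frac12\widetilde Y$ has the required properties.
\end{proof}

\section{Fillings, Hodge Systems and Duality Estimates}\label{sec:hodge}

The passage from the lattice to currents uses only classical tools.

\begin{proof}[Proof of Theorem \ref{filling}]
The first inequality is clear. For the second, let $\partial U=T$ with
$\M(U)<\infty$, and let $\epsilon>0$. By the deformation theorem
\cite[4.2.9]{Federer}, $T=T'+\partial R'$, where $T'$ is an integral cellular chain in
a cubical grid of side $\epsilon$, and $R'$ is integral with
$\M(R')\le C\epsilon\M(T)$. Thus $T'=\partial(U-R')$. As $\epsilon$ is arbitrary, it
suffices after rescaling to treat the case in which $T$ is a cellular chain of
$\Z^d$.

Fix $\psi\in C_c^\infty((0,1))$ with integral one, and put
$\phi(t):=\int_t^{t+1}\psi$. To a unit cell $\sigma=x+[0,1]^I$ associate the form
\begin{align*}
\omega_\sigma(z):=\prod_{a\in I}\psi(z_a-x_a)\prod_{a\notin I}\phi(z_a-x_a)\,\dd z_I,
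\end{align*}
and let $\Pi U:=\sum_\sigma U(\omega_\sigma)\sigma$. Since
$\phi'(t)=\psi(t+1)-\psi(t)$, the map $\Pi$ commutes with $\partial$. It fixes cellular
chains, and $\M(\Pi U)\le C\M(U)$. The nearest point projection onto a box containing
the support of $T$ induces a cellular chain map which does not increase mass. Applying
it to $\Pi U$, we obtain a finite real cellular chain $U_1$ with $\partial U_1=T$ and
$\M(U_1)\le C\M(U)$.

Because $T$ is integral, $U_1$ is a cycle modulo one. Theorem \ref{lifting}, with
$k=d-m$, gives a real cellular cycle $U_2\equiv U_1\pmod1$ with
$\M(U_2)\le C\M(U_1)$. Then $R:=U_1-U_2$ is integral, $\partial R=T$, and
$\M(R)\le C\M(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
For $\epsilon>0$ and $y\in[0,1]^d$ let
\begin{align*}
F_{\epsilon,y}:=\sum_\sigma\Big(\int_\sigma F\Big)\sigma^*.
\end{align*}
Here $\sigma$ runs over the $k$-cells of $\epsilon(y+\Z^d)$, and the dual cell
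$\sigma^*$ is oriented so that $\sigma\times\sigma^*$ is positive. By Fubini's theorem
this is defined for almost every $y$, and
\begin{align}\label{discretization}
\int_{[0,1]^d}\M(F_{\epsilon,y})\,dy\le C\|F\|_{L^1}.
\end{align}
Up to sign, the coefficients of $\partial F_{\epsilon,y}$ are the fluxes of $F$ through
the boundaries of the $(k+1)$-cells. For almost every $(\epsilon,y)$ they are summable
integers, so that $\partial F_{\epsilon,y}$ is an integral current.

If $G$ is a smooth compactly supported $k$-form, then $G_{\epsilon,y}\to G$ weakly as
$\epsilon\to0$, for any choice of $y=y(\epsilon)$. The masses, boundary masses and
supports stay bounded. By the compactness theorem for normal currents
\cite[4.2.17]{Federer},
\begin{align*}
\sup_y\Fill_\R(\partial G_{\epsilon,y}-\partial G)
\le\sup_y\mathcal F_\R(G_{\epsilon,y}-G)\to0.
\end{align*}
Moreover,
\begin{align*}
\Fill_\R(\partial F_{\epsilon,y}-\partial F)\le\M((F-G)_{\epsilon,y})
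+\Fill_\R(\partial G_{\epsilon,y}-\partial G)+\M(G-F).
\end{align*}
Choose $G$ close to $F$ in $L^1$, then $\epsilon$ small, and then $y$ by means of
\eqref{discretization} for $F-G$. This makes the left side as small as we please, with
$\partial F_{\epsilon,y}$ integral. Assuming $F\ne0$, we obtain integral currents
$T_j$, with $T_0=0$, such that
\begin{align*}
\Fill_\R(T_j-\partial F)\le2^{-j}\M(F),\qquad j\ge0.
\end{align*}
By Theorem \ref{filling} there are integral currents $R_j$, $j\ge1$, with
$\partial R_j=T_j-T_{j-1}$ and $\M(R_j)\le C2^{-j}\|F\|_{L^1}$. The series
$R:=\sum_jR_j$ converges in mass. Hence $R$ is rectifiable with integer multiplicity,
$\M(R)\le C\|F\|_{L^1}$, and $\partial R=\lim_jT_j=\partial F$.

Thus $F-R$ is a closed $k$-form whose coefficients are finite measures. Let
$Z:=\dd^*(-\Delta)^{-1}(F-R)$, the convolution of $F-R$ with a kernel homogeneous of
degree $1-d$. Apply \eqref{HRS} to the mollifications of $F-R$. The equations pass to
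the limit in distributions. The Littlewood--Paley pieces converge pointwise, so the
estimate passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{duality}]
We have $p\Fill_\R(T)=\Fill_\R(pT)\le\Fill_\Z(pT)$. By the Hahn--Banach theorem, the
supremum in (1) equals $\Fill_\R(T)$ when forms are measured by their comass. Thus (1)
follows from Theorem \ref{filling}. For (3), divide the cycle by $p$, apply Theorem
\ref{lifting}, and multiply the lift by $p$.

For (2), we may assume that $T$ has dimension less than $d$, since otherwise both sides
are the mass. Let $T=X+\partial Y$, where $X,Y$ are compactly supported real currents
of finite mass, and put $\mu:=\M(X)+\M(Y)$. Theorem \ref{filling} gives an integral
current $X'$ with $\partial X'=\partial T=\partial X$ and $\M(X')\le C\mu$; in dimension
zero we take $X'=0$. Let $T':=T-X'$. In $\R\times\R^d$, the current
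\begin{align*}
[0,1]\times(X-X')+(\partial[0,1])\times Y
\end{align*}
has mass at most $C\mu$ and boundary $(\partial[0,1])\times T'$. By Theorem
\ref{filling} in dimension $d+1$, an integral current $W$ with $\M(W)\le C\mu$ has the
same boundary. By slicing, there is $t\in(0,1)$ such that the restriction $W_t$ of $W$
to $(-\infty,t)\times\R^d$ is integral and
\begin{align*}
\partial W_t=\Sigma-\{0\}\times T',\qquad\M(\Sigma)\le\M(W).
\end{align*}
Projecting to $\R^d$ gives $\mathcal F_\Z(T')\le2\M(W)$, and hence
$\mathcal F_\Z(T)\le C\mu$.
\end{proof}

\section{Optimality and a Simplification for Odd Moduli}\label{sec:optimal}

The hypothesis of Theorem \ref{hodge} cannot be weakened. Suppose that
$F\in L^1(\R^d;\Lambda^k\R^d)$ and that $F-R$ is closed for some integer multiplicity
rectifiable current $R$ of finite mass. For a $k$-cube $f$ in the directions $I$, the
function $x\mapsto\int_{x+f}F$ is the convolution of the component $F_I$ with
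$\mathcal H^k|_{-f}$. By the area formula, the same convolution for $R$ is the function
which counts the points where $x+f$ meets $R$, with sign and multiplicity, and so it is
integer valued. For the closed form $F-R$, the signed sum of these convolutions over the
facets of a $(k+1)$-cube is zero. Therefore $F$ has integer fluxes.

The three factors in Proposition \ref{three} cannot be reduced to two. Let $V$ be the
unit flow around a square of side $2^N$ in the dual lattice. For each $q\le N-4$ there
are at least $c\,2^N2^{q(n-1)}$ boxes in $\Q_q$ with two facets of flux $\pm1$. The
corresponding sum is thus at least $cN\|V\|$, where $c=c(n)>0$.

Lastly, Theorem \ref{young} is the special case of Theorem \ref{lifting} in which $A$
takes the values $0$ and $\frac12$, and it entered our proof only through this element
of order two. If $A$ takes values in $\frac1p\Z/\Z$ with $p$ odd, one can replace
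$\Gamma$ by $\R$ and let $\Phi(a)$ be the representative of $a$ in
$(-\frac12,\frac12)$. This map is odd, so the sum in Lemma \ref{rounding} vanishes
unless $a_3\ne0$, in which case $|a_1||a_2||a_3|\ge p^{-3}$. The argument of Section
\ref{sec:lifting} then produces a real lift directly. For each odd $p$ this gives a short
proof of the theorem of \cite{Young}, with a constant depending on $p$, which makes no use
of uniform rectifiability.

\end{document}
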